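\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\rr}{\overline{\mathrm{rk}}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}[lem]{Definition}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title{Acylindrically Hyperbolic One-Relator Groups and Large Mapping Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a non-cyclic one-relator group is acylindrically hyperbolic
unless it is a generalised Baumslag--Solitar group. More generally, an infinite
subgroup of a one-relator group, finitely generated or not, is acylindrically
hyperbolic exactly when it has no infinite cyclic $s$-normal subgroup. The main
step is to prove that every strictly ascending HNN extension of a non-abelian
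free group of finite rank is acylindrically hyperbolic. This solves two problems
of Minasyan and Osin. Finally we show that all these HNN extensions are large.
\end{abstract}

\section{Introduction}

The acylindrically hyperbolic groups of Osin \cite{os} share many features with
non-elementary word hyperbolic groups. They are SQ-universal \cite{dgo}, meaning
that every countable group embeds in one of their quotients. They have infinite
dimensional second bounded cohomology \cite{bf}, and when finitely generated they
contain Morse elements \cite{sis}. There is one simple obstruction to belonging
to this class. A subgroup $C$ of $G$ is \emph{$s$-normal} if $C\cap gCg^{-1}$ is
infinite for every $g\in G$, and an acylindrically hyperbolic group has no
infinite cyclic $s$-normal subgroup \cite[Corollary 1.5]{os}. Given a class of
infinite groups, we can ask whether this is the only obstruction.

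We consider two classes. The first consists of the one-relator groups, always
taken to be finitely generated. The second consists of the ascending HNN
extensions, or mapping tori, $F*_\theta$, where $\theta$ is an injective
endomorphism of a free group $F$ of finite rank. Such an extension is
\emph{strictly ascending} if $\theta$ is not surjective. Minasyan and Osin proved
that one-relator groups with at least three generators are acylindrically
hyperbolic. They asked which two-generator one-relator groups, and which groups
$F*_\theta$, have this property \cite[Problems 8.1 and 8.2]{mios}.

Button and Kropholler \cite{bk} suggested answers to both problems. They also
showed that generalised Baumslag--Solitar groups are soluble or SQ-universal.
This reduced P.\,M.\,Neumann's conjecture \cite{pmn}, that every one-relator group
is soluble or SQ-universal, to the case of strictly ascending HNN extensions.
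Nyberg-Brodda \cite{nb} has recently proved the conjecture, for all finitely
generated subgroups of one-relator groups, by showing that $F*_\theta$ virtually
surjects onto a non-elementary word hyperbolic group when $F$ is non-abelian.
(He reports that Button had also announced a proof of the conjecture.) This does
not decide whether $F*_\theta$ is itself acylindrically hyperbolic, and strictly
ascending extensions remain a separate case in the classifications
\cite[Proposition 6.1]{mv} and \cite[Proposition 2.2]{nb}. Our main purpose is to
remove that case.

In Section 2 we use a theorem of Mutanguha \cite{mut} to make a strictly
ascending extension act by homotheties on an $\R$-tree. In Section 3 we turn this
into an isometric action on a hyperbolic graph. The outcome is Corollary
\ref{torus}: if $F$ is non-abelian then $F*_\theta$ is acylindrically hyperbolic
unless $\theta$ is an automorphism of finite order in $\mathrm{Out}(F)$.

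Section 4 contains our main result, Theorem \ref{main}. It says that an infinite
subgroup of a one-relator group is acylindrically hyperbolic if and only if it
has no infinite cyclic $s$-normal subgroup. The subgroup need not be finitely
generated. In particular every one-relator group is cyclic, a generalised
Baumslag--Solitar group, or acylindrically hyperbolic (Corollary \ref{onerel}).
Thus both problems of Minasyan and Osin have the answers suggested in \cite{bk},
and the SQ-universality theorem of \cite{nb} follows from
\cite[Theorem 3.2]{bk}. An example shows that acylindrical hyperbolicity cannot
be replaced here by relative hyperbolicity.

In the final section we strengthen the result of \cite{nb} on virtual quotients.
Theorem \ref{large} states that if $F$ is non-abelian then $F*_\theta$ is
\emph{large}, that is, it virtually surjects onto a non-abelian free group. This
was expected in \cite{bk}. We have not seen it proved elsewhere, although it can
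also be extracted from the proof of \cite[Theorem A]{nb} by using the recent
preprint \cite[Theorem 1.2]{oai2}. Our proof uses neither. We do not determine
which one-relator groups are large.

\section{Trees for injective endomorphisms}

\subsection{Preliminaries}

In this section $F$ is free of finite rank at least 2 and
\[G=F*_\theta=\langle F,t\mid txt^{-1}=\theta(x)\mbox{ for }x\in F\rangle.\]
Let $\chi:G\to\Z$ send $F$ to 0 and $t$ to 1. Its kernel
$N=\bigcup_{n\geq0}t^{-n}Ft^n$ is locally free. Every element of $G$ has the form
$t^{-i}xt^j$ with $x\in F$ and $i,j\geq 0$, so it is conjugated by $t^i$ to
$xt^{j-i}$.

A \emph{free splitting} of $F$ is a simplicial tree $T$, other than a point, with
a minimal action of $F$ having trivial edge stabilisers. There are finitely many
orbits of edges, and each vertex stabiliser is a proper free factor of $F$,
possibly trivial.

\begin{defn}
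A \emph{tree embedding} for $\theta$ is a continuous injective map $f:T\to T$ of
a free splitting which sends vertices to vertices and satisfies
$f(xp)=\theta(x)f(p)$ for $x\in F$ and $p\in T$. It is \emph{irreducible} if for
any edges $e,e'$ there is $n\geq1$ such that $f^n(e)$ contains an $F$-translate of
$e'$.
\end{defn}

A locally injective map of trees is injective. So Mutanguha's construction of
expanding relative immersions gives the following.

\begin{thm}\label{mut} (\cite[Theorem 4.5]{mut})
If $\theta$ is injective and not surjective then it has a tree embedding.
\end{thm}

We also need a well known fact about automorphisms.

\begin{lem}\label{poly}
A polynomially growing automorphism $\theta$ has a tree embedding.
\end{lem}
\begin{proof}
Take a relative train track representative \cite[Theorem 5.12]{bh} on a graph
with no vertices of valence one. This map is onto and has no exponentially
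growing strata, so the transition matrix of its top stratum is a permutation
matrix. Lift it to a $\theta$-equivariant map of the universal cover and collapse
all edges lying over lower strata. The induced map of the resulting free
splitting is a bijection on edges, so it is injective.
\end{proof}

If $\theta(F)$ lies in a proper free factor $F'$ of $F$, then $G$ is also the
ascending HNN extension of $F'$ by $\theta|_{F'}$, and $F'$ has smaller rank.
Thus the hypothesis in the next lemma can always be arranged.

\begin{lem}\label{irred}
Suppose that $\theta(F)$ lies in no proper free factor of $F$. Then any tree
embedding for $\theta$ induces an irreducible one on collapsing some orbits of
edges.
\end{lem}
\begin{proof}
Let $\Delta$ be the directed graph whose vertices are the orbits of edges of $T$,
with an arrow from $Fe$ to $Fe'$ for each translate of $e'$ in $f(e)$. If no arrow
entered $Fe'$, then $f(T)$ would lie in one component of the complement of the
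open edges in $Fe'$. The stabiliser of this component would be a proper free
factor containing $\theta(F)$. Hence every vertex of $\Delta$ has an incoming
arrow.

Choose a strongly connected component $\Delta_0$ of $\Delta$ which receives no
arrows from outside. It must contain a directed cycle. Collapse all edges of $T$
whose orbits are not in $\Delta_0$, obtaining a free splitting $T'$. The union of
the collapsed edges is $f$-invariant, and the image of each remaining edge
contains a remaining edge. So $f$ induces a map $f'$ of $T'$ sending edges to
non-trivial paths. Every reduced edge path in $T'$ is the image of one in $T$,
and both $f$ and the collapse preserve reduced paths. Hence $f'$ is injective,
and it is irreducible by the choice of $\Delta_0$.
\end{proof}

\subsection{The construction}

Let $f:T\to T$ be an irreducible tree embedding. We form its limit tree, as is
usual for train track maps (see \cite{gjll}, and \cite{rey} for endomorphisms).
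By the Perron--Frobenius theorem there are $F$-invariant positive edge lengths
and a number $\lambda\geq1$ such that $|f(e)|=\lambda|e|$ for every edge $e$.
Here $\lambda=1$ exactly when $f$ sends edges to edges. We make $f$ linear on
edges. Being injective, it then multiplies all distances by $\lambda$.

Let $(\T,d)$ be the direct limit of copies $T_0,T_1,\ldots$ of $T$ under the maps
$f:T_n\to T_{n+1}$, where the metric on $T_n$ is scaled by $\lambda^{-n}$. These
maps are isometric embeddings, so $\T$ is an $\R$-tree. Write $[p,n]$ for the
point $p$ of $T_n$. The formulae
\[x[p,n]=[\theta^n(x)p,n],\qquad t[p,n]=[f(p),n],\qquad t^{-1}[p,n]=[p,n+1]\]
define an action of $G$ on $\T$, with
\begin{equation}\label{scale}
d(gp,gq)=\lambda^{\chi(g)}d(p,q).
\end{equation}
We identify $T$ with $T_0$. Then $t|_T=f$ and $\T$ is the increasing union of the
trees $t^{-n}T$. If $\lambda=1$ then $\T$ is a simplicial tree on which $G$ acts by
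automorphisms.

The group $N$ acts by isometries. If $x\in N$ is hyperbolic we write $A_x$ for its
axis and $\|x\|$ for its translation length. Arcs are closed and non-degenerate.

\begin{lem}\label{arcs}
(i) No non-trivial element of $N$ fixes an arc of $\T$ pointwise.\\
(ii) The stabiliser in $N$ of a line acts faithfully on it by translations.\\
(iii) If $x,y\in N$ are hyperbolic and $A_x\cap A_y$ contains an arc of length
greater than $\|x\|+\|y\|$, then $A_x=A_y$.
\end{lem}
\begin{proof}
For (i), apply a power of $t$ to move the arc into $T$ and conjugate the element
into $F$. Then (ii) follows, because an element acting as a reflection would have
order 2. For (iii) we may assume that $x$ and $y$ translate in the same direction
along the arc. Then $xy$ and $yx$ agree on an initial subarc, so $x$ and $y$
commute by (i), and hence have the same axis.
\end{proof}

\begin{lem}\label{point}
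If $p\in\T$ is fixed by a non-trivial element of $N$, then its stabiliser $G_p$ is
an ascending HNN extension $F'*_{\theta'}$ of a free group of smaller rank than
$F$. If $\theta$ is a polynomially growing automorphism then so is $\theta'$.
\end{lem}
\begin{proof}
We are free to replace $p$ by $t^np$. So assume that $p$ lies in $T$ and is fixed
by a non-trivial element of $F$, which makes it a vertex. Two of the vertices
$t^np$, $n\geq0$, lie in the same $F$-orbit, so $\chi(G_p)=m\Z$ for some $m>0$.
Take $s\in G_p$ with $\chi(s)=m$. Replacing $p$ once more, we may assume that
$s=xt^m$ with $x\in F$. Then $sFs^{-1}\leq F$ and $N=\bigcup_n s^{-n}Fs^n$.
Consequently $sF_ps^{-1}\leq F_p$ and $G_p\cap N=\bigcup_ns^{-n}F_ps^n$. So we can
take $F'$ to be the proper free factor $F_p$, and $\theta'$ to be conjugation by
$s$. This is a restriction of $\theta^m$ composed with an inner automorphism, and
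it is onto if $N=F$, which gives the last statement.
\end{proof}

\section{Acylindrically hyperbolic mapping tori}

For automorphisms $\theta$, Problem 8.2 of \cite{mios} was considered in
\cite[Section 4]{bk} and is settled by \cite[Corollary 1.5]{gh}. In the strictly
ascending case, $F*_\theta$ is word hyperbolic when it has no Baumslag--Solitar
subgroup \cite[Theorem 6.7]{mut}, and relative hyperbolicity is studied in
\cite{kri}. We will treat all subgroups of all the groups $F*_\theta$.

Say that a group \emph{satisfies $(*)$} if it is finite, has an infinite cyclic
$s$-normal subgroup, or is acylindrically hyperbolic. Virtually cyclic groups
satisfy $(*)$. So does any group with a non-trivial torsion free locally cyclic
normal subgroup, since each infinite cyclic subgroup of the latter is $s$-normal.

For simplicial trees we have the following consequence of \cite{mios}. It is
Lemma 2.1 of \cite{nb}, whose short proof we recall.

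\begin{lem}\label{simp}
Let $K$ act on a simplicial tree without inversions, fixing no vertex and no end.
If some finite edge path $I$ in the minimal invariant subtree has cyclic
pointwise stabiliser $C$, then $K$ satisfies $(*)$.
\end{lem}
\begin{proof}
We work in the minimal subtree. If some arc has finite pointwise stabiliser then
$K$ is virtually cyclic or acylindrically hyperbolic by \cite[Theorem 2.1]{mios}.
Otherwise $C$ is infinite, and two translates of $I$ lying on a common line have
commensurable pointwise stabilisers. Now $I$ lies on the axis $L$ of some
$s\in K$ \cite[Lemma 4.5]{mios}. Given $g\in K$, a line joining an end of $L$ to a
different end of $gL$ contains $s^iI$ and $gs^jI$ for some $i,j$. The sequence
$I,s^iI,gs^jI,gI$ shows that $C$ is commensurable with $gCg^{-1}$.
\end{proof}

When $\lambda>1$ the action of $G$ on $\T$ is not isometric, and we need another
space. Recall that a loxodromic element $x$ of a group $K$ acting isometrically
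on a hyperbolic geodesic space $(Y,\delta)$ is \emph{WPD} if, for some (hence any)
$o\in Y$ and every $\epsilon>0$, there is $n$ such that the set
\[W(\epsilon,n)=\{g\in K:\delta(o,go)\leq\epsilon,\
\delta(x^no,gx^no)\leq\epsilon\}\]
is finite. A group with such an element is virtually cyclic or acylindrically
hyperbolic \cite[Theorem 1.2]{os}.

\subsection{The graph of leaf segments}

In this subsection $f$ is an irreducible tree embedding with $\lambda>1$. A
\emph{tile} is an arc $ge\subset\T$, where $g\in G$ and $e$ is an edge of $T$. A
\emph{leaf segment} is an arc contained in a tile. Let $Y$ be the graph whose
vertices are the points of $\T$, with $p$ adjacent to $q$ if $[p,q]$ is a leaf
segment. It is connected because every arc lies in some $t^{-n}T$. The group $G$
acts on $Y$ by isometries of the graph metric $\delta$.

The next lemma is an instance of the principle that coning off convex subsets
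preserves hyperbolicity (compare \cite{kr}).

\begin{lem}\label{hyp}
Nearest point projection of $\T$ onto an arc does not increase $\delta$. The
graph $Y$ is hyperbolic.
\end{lem}
\begin{proof}
If $\pi$ is such a projection and $\pi(u)\neq\pi(v)$, then
$[\pi(u),\pi(v)]\subseteq[u,v]$. So $\pi$ sends adjacent vertices to equal or
adjacent vertices, proving the first statement. In particular
$\delta(p,r)\leq\delta(p,q)$ for $r\in[p,q]$. If $p\neq q$, any path in $Y$ from $p$
to $q$ has consecutive vertices $u,v$ with $r\in[u,v]$. Inserting $r$ between
them gives
\[\delta(p,q)\leq\delta(p,r)+\delta(r,q)\leq\delta(p,q)+1.\]
Fix $w\in\T$ and let $m_{pq}$ be the median of $w,p,q$ in $\T$. It follows that the
Gromov product in $Y$ satisfies
\[\delta(w,m_{pq})-1\leq(p\cdot q)_w\leq\delta(w,m_{pq})+\tfrac12.\]
For any $p,q,r\in\T$, one of $m_{pr},m_{qr}$ lies in $[w,m_{pq}]$. Hence
$(p\cdot q)_w\geq\min\{(p\cdot r)_w,(q\cdot r)_w\}-\frac32$.
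\end{proof}

\begin{lem}\label{tile}
Fix an edge $e_0$ of $T$. There is $c>0$ such that every leaf segment $\sigma$
contains a tile $ge_0$ of length at least $c|\sigma|$.
\end{lem}
\begin{proof}
Let $a$ and $b$ be the least and greatest edge lengths of $T$, and let
$\sigma\subseteq he$. For $n\geq0$ the tile $he=ht^{-n}f^n(e)$ is a concatenation
of tiles with lengths between $a\lambda^{\chi(h)-n}$ and $b\lambda^{\chi(h)-n}$.
Take the least $n\geq 0$ with $b\lambda^{\chi(h)-n}\leq|\sigma|/2$, noting that
$n\geq1$. Then $\sigma$ contains one of these tiles, and its length is at least
$a|\sigma|/(2b\lambda)$. By irreducibility each edge of $T$ contains a
$G$-translate of $e_0$. As there are finitely many orbits of edges, every tile
contains such a translate occupying a definite proportion of its length.
\end{proof}

Call the axis of a hyperbolic element of $N$ \emph{soft} if it is the axis of
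elements of $N$ with arbitrarily small translation length, and \emph{rigid}
otherwise. By (\ref{scale}) the action of $G$ preserves softness. By Lemma
\ref{arcs}(iii), two soft axes which share an arc are equal.

\begin{lem}\label{rigid}
If $x,y\in N$ are hyperbolic and $A_x\neq A_y$, then $\langle x,y\rangle$ contains
a hyperbolic element with rigid axis.
\end{lem}
\begin{proof}
By Lemma \ref{arcs}(iii) the intersection $A_x\cap A_y$ is bounded or empty. So
for large $n$ the element $z=x^ny^n$ is hyperbolic, and $A_z$ shares an arc with
each of $A_x$ and $A_y$. If all three axes were soft they would be equal.
\end{proof}

\begin{prop}\label{wpd}
If $x\in N$ is hyperbolic with rigid axis $A$, then $x$ is loxodromic and WPD for
the action of $G$ on $Y$.
\end{prop}
\begin{proof}
We first show that the leaf segments in $A$ have bounded length. If not, Lemma
\ref{tile} gives elements $g_i$ with $g_ie_0\subset A$ and $\chi(g_i)\to\infty$.
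The elements $g_i^{-1}xg_i$ of $N$ have translation lengths tending to 0, and
their axes $g_i^{-1}A$ all contain $e_0$. By Lemma \ref{arcs}(iii) these axes
coincide for large $i$. This common axis is soft, so $A$ is soft, a
contradiction.

Let $D$ be a bound for these lengths. For $p,q\in A$, projecting a geodesic of $Y$
onto $[p,q]$ gives
\begin{equation}\label{lower}
d(p,q)\leq D\,\delta(p,q).
\end{equation}
Thus $x$ is loxodromic on $Y$.

Now fix $o\in A$ and $\epsilon>0$. Put $\ell=\|x\|$ and choose $n$ so large that
\[n\ell-2D\epsilon>\max\{n\ell/\lambda,\,2\ell\}.\]
Let $I=[o,x^no]$, and let $J$ be obtained from $I$ by removing length $D\epsilon$
from each end. Take $g\in W(\epsilon,n)$. By Lemma \ref{hyp} and (\ref{lower}),
the projections of $go$ and $gx^no$ to $I$ are within $d$-distance $D\epsilon$ of
$o$ and $x^no$ respectively. Therefore $gI\supseteq J$, and
\[\lambda^{\chi(g)}n\ell=|gI|\geq|J|>n\ell/\lambda.\]
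Hence $\chi(g)\geq0$. As $W(\epsilon,n)$ is closed under inverses, $g$ lies in $N$.

The elements $x$ and $gxg^{-1}$ now both have translation length $\ell$, and their
axes share the arc $J$ of length greater than $2\ell$. So $gA=A$ by Lemma
\ref{arcs}(iii). Since $A$ is rigid, its stabiliser in $N$ acts faithfully on it
as a discrete group of translations. By (\ref{lower}) we have
$d(o,go)\leq D\epsilon$, which leaves finitely many possibilities for $g$.
\end{proof}

\subsection{The classification}

\begin{prop}\label{step}
Suppose that $\theta$ has an irreducible tree embedding, and let $K\leq G$. Then
either $K$ satisfies $(*)$, or $K\cap N\neq1$ and $K$ fixes a point of $\T$.
\end{prop}
\begin{proof}
Put $K_0=K\cap N$. If $K_0$ is trivial then $K$ is cyclic, and if $K_0$ is abelian
then it is locally cyclic. In both cases $(*)$ holds, so assume that $K_0$ is
non-abelian.

Suppose that $K_0$ has no hyperbolic elements. Each non-trivial element of $K_0$
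then fixes exactly one point, by Lemma \ref{arcs}(i). These points coincide,
since two elliptic isometries with disjoint fixed sets have hyperbolic product.
So $K_0$ has a unique fixed point, and $K$ fixes it.

Otherwise $K_0$ has two hyperbolic elements with different axes, for if not it
would preserve a line and be abelian by Lemma \ref{arcs}(ii). If $\lambda>1$ then
$K$ contains a loxodromic WPD element by Lemma \ref{rigid} and Proposition
\ref{wpd}. If $\lambda=1$ then $\T$ is simplicial, and we subdivide it to remove
inversions. The two axes have no common end, so $K$ fixes no vertex or end. Edge
stabilisers meet $N$ trivially and so are cyclic. Thus Lemma \ref{simp} applies.
\end{proof}

\begin{thm}\label{sub}
Every subgroup of an ascending HNN extension of a free group of finite rank
satisfies $(*)$.
\end{thm}
\begin{proof}
If the rank is at most 1 then $N$ is locally cyclic and the result is clear. For
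polynomially growing automorphisms it follows by induction on the rank, using
Lemmas \ref{poly} and \ref{irred}, Proposition \ref{step} and Lemma \ref{point}.

For an arbitrary automorphism, $G$ is hyperbolic relative to finitely many
mapping tori of polynomially growing automorphisms of free groups of finite rank
\cite{dl,gho} (see also \cite{gl}). A subgroup of a relatively hyperbolic group is
virtually cyclic, acylindrically hyperbolic, or conjugate into a peripheral
subgroup. So the theorem holds for all automorphisms.

For the general case we induct on the rank again. We may assume that $\theta$ is
not surjective and that $\theta(F)$ lies in no proper free factor. Theorem
\ref{mut} and Lemma \ref{irred} give an irreducible tree embedding, and we finish
with Proposition \ref{step} and Lemma \ref{point}.
\end{proof}

\begin{co}\label{torus}
Let $F$ be free of finite rank at least 2. Then $F*_\theta$ is acylindrically
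hyperbolic if and only if $\theta$ is not an automorphism of finite order in
$\mathrm{Out}(F)$. In particular every strictly ascending HNN extension of $F$ is
acylindrically hyperbolic.
\end{co}
\begin{proof}
If $\theta$ is such an automorphism then the centraliser of $F$ is an infinite
cyclic normal subgroup. Conversely, suppose that $G$ is not acylindrically
hyperbolic. By Theorem \ref{sub} it has an $s$-normal subgroup $\langle c\rangle$.
A non-abelian free group has no cyclic $s$-normal subgroup, so $c\notin N$. After
inverting and conjugating we have $c=xt^m$ with $x\in F$ and $m>0$. For each $y$ in
a basis of $F$ there are $i,j\neq0$ with $yc^iy^{-1}=c^j$, and applying $\chi$ gives
$i=j$. So some positive power $c^n$ centralises $F$, which means that
$\theta^{mn}$ is an inner automorphism.
\end{proof}

\section{One-relator groups and their subgroups}

Let $H=\langle X\mid w\rangle$ with $X$ finite and $w$ cyclically reduced. A
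\emph{Magnus subgroup} is one generated by a subset of $X$ which omits a letter
occurring in $w$. It is free on this subset by the Freiheitssatz. To deal with
infinitely generated subgroups we need to control intersections with Magnus
subgroups. For a free group $S$ put $\rr(S)=\max\{\mathrm{rank}(S)-1,0\}$, which
may be infinite. Inequalities of the following kind are due to Linton \cite{lin}.
We include a proof by the $L^2$-method of \cite{aj}. The last statement is a
theorem of Bagherzadeh \cite{bag}.

\begin{lem}\label{inert}
Let $A$ be a Magnus subgroup of a torsion free one-relator group $H$. For every
free subgroup $S\leq H$,
\[\sum_{ShA\in S\backslash H/A}\rr(S\cap hAh^{-1})\leq\rr(S).\]
In particular $A\cap hAh^{-1}$ is cyclic for $h\notin A$.
\end{lem}
\begin{proof}
The universal cover of the presentation complex is contractible \cite{lyn}. In
it, the preimage of the rose on the generators of $A$ is a disjoint union of
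trees indexed by $H/A$. The relative chain complex therefore gives an exact
sequence of left modules
\[0\longrightarrow\Z H\longrightarrow(\Z H)^m\longrightarrow M\longrightarrow0,
\qquad M=\ker(\Z[H/A]\to\Z).\]
The first map is right multiplication by a vector with some non-zero entry
$\alpha\in\Z H$. Now $H$ is locally indicable \cite{bro}, hence right orderable
\cite{buh}, so multiplication by $\alpha$ is injective on $\ell^2(H)$ by Linnell's
theorem \cite{linn}.

Let $\mathcal N$ be the group von Neumann algebra of $S$. The right $\Z H$-module
$\mathcal N\otimes_{\Z S}\Z H$ embeds in $\ell^2(H)$, so
$\mathrm{Tor}_1^{\Z S}(\mathcal N,M)=0$. Consequently
\[\mathrm{Tor}_1^{\Z S}(\mathcal N,\Z[H/A])=
\bigoplus_{ShA}H_1(S\cap hAh^{-1};\mathcal N)\]
embeds in $H_1(S;\mathcal N)$. For $L\leq S$, the von Neumann dimension of
$H_1(L;\mathcal N)$ is the first $L^2$-Betti number of $L$, which is $\rr(L)$ (see
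\cite[Chapter 6]{luck}). This proves the inequality. When $S=A$ the trivial
double coset already contributes $\rr(A)$, so the other terms vanish.
\end{proof}

The next proposition describes the stabilisers of ends in a Magnus splitting. The
bound for finite paths in its proof also appears in \cite[Section 3]{oai1}; see
also \cite{lin}.

\begin{prop}\label{ends}
Let $G$ be an HNN extension of a torsion free one-relator group $H$ whose
associated subgroups are Magnus subgroups. Let $\xi$ be an end of the Bass--Serre
tree. Then either $G_\xi$ has a locally cyclic normal subgroup with quotient
embedding in $\Z$, or $G_\xi$ is an ascending HNN extension of a free group of
finite rank.
\end{prop}
\begin{proof}
Orient the edges of the tree $G$-invariantly. Let $e_0e_1\ldots$ be a ray to $\xi$,
and let $R_i$ be the pointwise stabiliser of $\rho_i=e_ie_{i+1}\ldots$. The
increasing union $R=\bigcup R_i$ is the kernel of the homomorphism
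$\beta:G_\xi\to\Z$ measuring translation towards $\xi$. If every $R_i$ is cyclic we
are in the first case, so assume that $R_0$ is not. By Lemma \ref{inert}, two
distinct edges with the same initial vertex, or the same terminal vertex, have
cyclic common stabiliser. Thus $\rho_0$ is coherently oriented, say towards $\xi$.

Let $E$ be the stabiliser of $e_0$, a free group of finite rank. For an $E$-set
$\Omega$, write $\rr(\Omega)$ for the sum of $\rr(E_\omega)$ over orbit
representatives $\omega$. This is the supremum of $-\chi_{\mathrm{Eul}}(\Lambda)$
over all finite subgraphs $\Lambda$, possibly empty, of the Schreier graph of
$\Omega$ with respect to a basis of $E$. Here $\chi_{\mathrm{Eul}}$ denotes Euler
characteristic.

Let $\Omega_n$ be the set of directed paths of length $n$ starting with $e_0$, and
$\Omega_\infty$ the set of directed rays starting with $e_0$. The edges leaving a
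vertex are identified with $H/A$, for one of the associated subgroups $A$.
Applying Lemma \ref{inert} to the stabiliser of each path gives
$\rr(\Omega_{n+1})\leq\rr(\Omega_n)$, so $\rr(\Omega_n)\leq\rr(E)$ for all $n$.
Distinct rays have distinct initial segments of any sufficiently great length.
So each finite subgraph of the Schreier graph of $\Omega_\infty$ embeds in that of
some $\Omega_n$, and hence $\rr(\Omega_\infty)\leq\rr(E)$.

As $G$ is transitive on edges, it follows that each $R_i$ has finite rank, and that
only finitely many $G$-orbits of directed rays have non-cyclic stabiliser. So two
of the rays $\rho_i$ lie in the same orbit, and $\beta\neq0$. Choose $s\in G_\xi$
which maps to a generator of the image of $\beta$ and translates away from $\xi$.
For large $i$ the ray $\rho_i$ lies on the axis of $s$. Then $sR_is^{-1}\leq R_i$
and $R=\bigcup_ns^{-n}R_is^n$, so $G_\xi$ is an ascending HNN extension of $R_i$.
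\end{proof}

We can now prove the main result. The passage down the Magnus hierarchy follows
\cite{mv} and \cite{nb}. The new ingredient is the treatment of fixed ends.

\begin{thm}\label{main}
An infinite subgroup $K$ of a one-relator group is acylindrically hyperbolic if
and only if it has no infinite cyclic $s$-normal subgroup.
\end{thm}
\begin{proof}
We must show that every subgroup $K$ of $\langle X\mid w\rangle$ satisfies $(*)$,
and we induct on the length of $w$. Subgroups of word hyperbolic groups satisfy
$(*)$, and one-relator groups with torsion are word hyperbolic \cite{new}. This
covers the case where $w$ involves at most one generator. Otherwise our group
embeds in a one-relator group $G$ which is an HNN extension, over Magnus
subgroups, of a one-relator group $H$ with a shorter relator
\cite[Section IV.5]{ls}. We may assume that $G$ is torsion free.

Let $K$ act on the oriented Bass--Serre tree. If it fixes a vertex we are done by
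induction. If it fixes an end we are done by Proposition \ref{ends} and Theorem
\ref{sub}. In the remaining case its minimal subtree is not a coherently oriented
line, so contains two distinct edges with the same initial or the same terminal
vertex. Their common stabiliser is cyclic by Lemma \ref{inert}, and Lemma
\ref{simp} applies.
\end{proof}

Recall that a generalised Baumslag--Solitar group is the fundamental group of a
finite graph of groups with all vertex and edge groups infinite cyclic. Its
vertex groups are $s$-normal, so it is never acylindrically hyperbolic.

\begin{co}\label{onerel}
A finitely generated subgroup of a one-relator group is virtually cyclic, a
generalised Baumslag--Solitar group, or acylindrically hyperbolic. A non-cyclic
one-relator group is acylindrically hyperbolic if and only if it is not a
generalised Baumslag--Solitar group.
\end{co}
\begin{proof}
Suppose that the subgroup $K$ has an infinite cyclic $s$-normal subgroup but is
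not virtually cyclic. Then $K$ is not a subgroup of a word hyperbolic group. So
the ambient group is torsion free and $K$ is not free, whence $K$ has
cohomological dimension 2 \cite{lyn}. A finitely generated group of cohomological
dimension 2 with an infinite cyclic $s$-normal subgroup is a generalised
Baumslag--Solitar group \cite[Theorem C]{krp}. The second statement follows
because a virtually cyclic one-relator group is cyclic.
\end{proof}

Relative hyperbolicity would be too much to ask in Corollaries \ref{torus} and
\ref{onerel}. The group $G=\langle a,t\mid t^2at^{-2}=a^2\rangle$ is a strictly
ascending HNN extension of the free group on $a$ and $tat^{-1}$, so it is
acylindrically hyperbolic. In any relatively hyperbolic structure on $G$, the
subgroup $\langle a,t^2\rangle\cong BS(1,2)$ lies in a conjugate $P$ of a peripheral
subgroup, and $P$ is malnormal (see \cite[Lemma 4.3]{bk}). As $t$ commutes with
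$t^2$ we get $t\in P$, so $P=G$.

\section{Large mapping tori}

Let $F$ again be free of finite rank at least 2. Button proved that $F*_\theta$ is
large if it contains $\Z^2$ \cite[Corollary 4.6]{def1}, or if $\theta$ is an
automorphism \cite{meq}. To handle the other cases we divide a tree embedding by
a finite index subgroup of $F$, so as to obtain a train track map of a finite
graph. This is a form of Dehn filling, as are the quotients used in \cite{nb}.

Let $h$ be a map of a graph to itself which sends vertices to vertices and edges
to non-trivial edge paths. Write $Dh(e)$ for the first edge of $h(e)$. A
\emph{turn} is a pair $\{e,e'\}$ of distinct oriented edges with the same initial
vertex, and the path $e^{-1}e'$ \emph{crosses} it. The turn is \emph{legal} if
$Dh^n(e)\neq Dh^n(e')$ for all $n$. A reduced path is legal if it crosses only
legal turns, and $h$ is a \emph{train track map} if it sends each edge to a legal
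path. It is \emph{irreducible} if its transition matrix is, and \emph{expanding}
if the lengths of the iterated images of each edge tend to infinity.

We use the following results, with $\theta$ injective and all graphs finite and
connected.
\begin{itemize}
\item[(a)] $F*_\theta$ is residually finite \cite{bosp}.
\item[(b)] $F*_\theta$ is word hyperbolic unless $\theta^k(c)$ is conjugate to
$c^j$ for some $c\neq1$ and $j,k\geq1$ \cite[Theorem 6.7]{mut}.
\item[(c)] Let $h$ be an expanding irreducible train track map of a graph
$\Gamma$. The group $Q=\pi_1(\Gamma)/\bigcup_n\ker h_*^n$ is free, and $h_*$ induces
an injective endomorphism $\psi$ of $Q$. This is again represented by an expanding
irreducible train track map \cite[Theorem 1.1]{dkl}. The mapping torus $M(h)$ has
fundamental group $Q*_\psi$.
\item[(d)] If $\theta$ is represented by an expanding irreducible train track map
and $F*_\theta$ is word hyperbolic, then $F*_\theta$ acts freely and cocompactly on
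a CAT(0) cube complex \cite{hgws}, and so is large \cite{ag}.
\end{itemize}

Let $f:T\to T$ be an irreducible tree embedding for $\theta$. Let $G_0$ be a finite
index normal subgroup of $G=F*_\theta$, and put $F_0=F\cap G_0$. Then
$\theta^{-1}(F_0)=F_0$, so $\theta$ induces a bijection of $F/F_0$. Also $f$ induces
a map $\bar f$ of the finite graph $\Gamma=F_0\backslash T$. The natural surjection
$F_0\to\pi_1(\Gamma)$ carries $\theta$ to $\bar f_*$. Hence the finite index
subgroup $\langle F_0,t\rangle$ of $G$ surjects onto $\pi_1(M(\bar f))$.

\begin{lem}\label{legal}
(i) Given finitely many turns of $T$, we can choose $G_0$ so that all their
$F$-translates project to legal turns of $\Gamma$.\\
(ii) For any $G_0$, the edges of $\Gamma$ can be partitioned into classes, each
spanning an $\bar f$-invariant subgraph with irreducible transition matrix.
\end{lem}
\begin{proof}
(i) Let $\{e,e'\}$ be one of the turns. If $Df^n(e)$ and $Df^n(e')$ never lie in the
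same $F$-orbit there is nothing to do. Otherwise take the least $m\geq0$ for which
$Df^m(e')=xDf^m(e)$ with $x\in F$. As $f$ is injective, $x\neq1$. For $j\geq0$ the
only element of $F$ taking $Df^{m+j}(e)$ to $Df^{m+j}(e')$ is $\theta^j(x)$, which is
conjugate to $x$ in $G$. So the turn and its translates project to legal turns
provided that $x\notin G_0$. By (a) we can arrange this for all the given turns.

(ii) Let $\Delta$ be the directed graph from the proof of Lemma \ref{irred}, and
let $\bar\Delta$ be the corresponding graph for $\bar f$. An occurrence of $xe'$ in
$f(e)$ gives an arrow from $F_0ye$ to $F_0\theta(y)xe'$ for each coset $F_0y$. Since
$F_0y\mapsto F_0\theta(y)x$ is a bijection, $\bar\Delta\to\Delta$ is a finite
covering. Each arrow of $\Delta$ lies on a directed cycle, so the same holds in
$\bar\Delta$. Thus the components of $\bar\Delta$ are strongly connected.
\end{proof}

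Call a turn of $T$ \emph{taken} if it is crossed by $xf^n(e)$ for some $x\in F$,
$n\geq1$ and edge $e$.

\begin{lem}\label{branch}
Suppose that $\theta$ is not surjective and that $\theta(F)$ lies in no proper free
factor. Then $\theta$ has an irreducible tree embedding for which either
$\lambda=1$, or some oriented edge belongs to two different taken turns.
\end{lem}
\begin{proof}
Take an irreducible tree embedding $f:T\to T$ for which neither condition holds.
As $\lambda>1$, irreducibility shows that each edge lies in the interior of some
$xf^n(e)$. So each oriented edge belongs to exactly one taken turn. Each edge
therefore lies on a unique line all of whose turns are taken, and two such lines
meet in at most a vertex. These lines are permuted by $F$. Since $Df$ preserves
taken turns, $f$ maps each of them onto another, and distinct lines have distinct
images.

Replace each line by the cone on its vertex set, as in \cite{gui}. This gives a
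tree $T'$ with an injective $\theta$-equivariant map $f'$ sending edges to edges.
By Lemma \ref{arcs}(ii), edge stabilisers of $T'$ are trivial and $F$ fixes no cone
point. Nor does $F$ fix a vertex of $T$. The minimal subtree of $T'$ is the union of
the axes, so it is $f'$-invariant. Applying Lemma \ref{irred} to it gives an
irreducible tree embedding with $\lambda=1$.
\end{proof}

\begin{thm}\label{large}
Every ascending HNN extension of a non-abelian free group of finite rank is large.
\end{thm}
\begin{proof}
Write $G=F*_\theta$ with $F$ of least rank. By \cite{meq} we may assume that
$\theta$ is not surjective, and we take $f$ as in Lemma \ref{branch}. It is enough
to choose $G_0$ so that $\pi_1(M(\bar f))$ is large.

First suppose that $\lambda=1$. High powers of two hyperbolic elements of $F$ with
different axes generate a free subgroup $S$ of rank 2 acting freely on $T$. Its
minimal subtree $T_S$ has finitely many $S$-orbits of turns, and we apply Lemma
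\ref{legal}(i) to these. Then $(S\cap F_0)\backslash T_S\to\Gamma$ is an immersion,
so $\pi_1(\Gamma)$ is non-abelian. By Lemma \ref{legal}(ii) the map $\bar f$
permutes the edges of $\Gamma$, so it has finite order. Thus $M(\bar f)$ is finitely
covered by $\Gamma\times S^1$, whose fundamental group is large.

Now suppose that $\lambda>1$ and that $\{e,e_1\}$ and $\{e,e_2\}$ are different taken
turns. Apply Lemma \ref{legal}(i) to $\{e_1,e_2\}$ and to the finitely many orbits
of turns crossed by $f$-images of edges. Then $\bar f$ is an expanding train track
map. We keep the names $e,e_1,e_2$ for the images of these edges in $\Gamma$. As
$\theta$ is onto modulo $F_0$, each of the paths $e^{-1}e_1$ and $e^{-1}e_2$ occurs
in an iterated $\bar f$-image of an edge. In particular $e,e_1,e_2$ lie in one class
of Lemma \ref{legal}(ii). Collapse to a point each component of the subgraph
spanned by the other classes. We obtain an expanding irreducible train track map
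$h$ for which $\{e_1,e_2\}$ is legal, and $\pi_1(M(\bar f))$ surjects onto
$\pi_1(M(h))=Q*_\psi$, in the notation of (c).

We claim that $\psi^k(c)$ is not conjugate to $c^j$ for any $c\neq1$, $k\geq1$ and
$j\geq2$. Otherwise, on representing $c$ by a loop and applying a high power of
$h$, we find a non-trivial cyclically reduced loop $\gamma$ with $h^k(\gamma)$
freely homotopic to $\gamma^j$. Applying $h$ and reducing does not increase the
number of illegal turns in a loop, so $\gamma$ is legal. Each loop $h^n(\gamma)$ is
therefore a power of one of $\gamma,h(\gamma),\ldots,h^{k-1}(\gamma)$. So these
loops, read as bi-infinite sequences of oriented edges, have a common period $P$.
By irreducibility every iterated image of an edge occurs in one of these
sequences or its reverse. Hence the paths $h^n(e^{-1})h^n(e_1)$ and
$h^n(e^{-1})h^n(e_2)$ have period $P$. Once $h^n(e)$ has at least $P$ edges, this
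forces $Dh^n(e_1)=Dh^n(e_2)$. That contradicts legality and proves the claim.

A long iterated image of an edge repeats an oriented edge, so there is a legal
loop. Its iterated images are cyclically reduced and have unbounded length. Thus
$Q$ is non-trivial and $\psi^2$ is not the identity. Together with the claim, this
shows that $Q$ is not cyclic. If $Q*_\psi$ is word hyperbolic then it is large by
(c) and (d). If not, then by (b) and the claim some $c\neq1$ is conjugate to
$\psi^k(c)$ with $k\geq1$. So $Q*_\psi$ contains $\Z^2$, and it is large by
\cite[Corollary 4.6]{def1}.
\end{proof}

In particular these groups have infinite virtual first Betti number. So case (ii)
of \cite[Corollary 3.4]{bk} occurs only for soluble Baumslag--Solitar groups, as
was conjectured there. We do not know whether every residually finite one-relator
group is soluble or large.

\end{document}
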